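\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ba}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\title[The generalized Terao Conjecture for bounded multiplicity]
{The generalized Terao Conjecture for line arrangements of bounded multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

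\begin{document}

\begin{abstract}
The generalized Terao Conjecture predicts that the freeness defect of a complex
line arrangement is determined by its intersection lattice. It is false in
general. We prove that, for every $m$, it holds for all but finitely many
lattices whose points have multiplicity at most $m$. The same follows for
Terao's Conjecture, and only finitely many of these lattices belong to free or
nearly free arrangements. More precisely, for $d$ lines with bounded
multiplicities, every nonzero Jacobian relation has degree at least
$(2/3-o(1))d$, and the constant $2/3$ is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Consider an arrangement $\A\colon f=0$ of $d$ lines in $\PP^2_\C$. Denote by
$n_k$ the number of its points of multiplicity $k$, by $m(\A)$ the largest
multiplicity, and by $\tau(\A)=\sum(k-1)^2n_k$ the Tjurina number. These numbers
can be read from the intersection lattice. Two finer invariants are the least
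degree $r(\A)$ of a nonzero relation among $f_x,f_y,f_z$, and the freeness
defect $\nu(\A)$, the largest dimension of a graded piece of the Jacobian
module. The arrangement is free when $\nu(\A)=0$ and nearly free when
$\nu(\A)=1$. By a formula of Dimca, see \cite[(1.2)]{DP},
\begin{equation}\label{eq:nu}
\nu(\A)=\lceil 3(d-1)^2/4\rceil-\tau(\A)\qquad\text{whenever }r(\A)\ge(d-2)/2 .
\end{equation}
The following statement implies Terao's Conjecture for line arrangements.

\begin{conjecture}[{\cite[Conjecture 1.1]{DP}}]\label{C1}
The intersection lattice of $\A$ determines $\nu(\A)$.
\end{conjecture}

It is equivalent to a positive answer to \cite[Question 7.12]{CHMN}. Dimca and
Pokora \cite{DP} approached it through the value of $m(\A)$. They showed that
it holds for $m(\A)\le3$, for $d\le12$, and for $d=13$ with $m(\A)\neq5$. Anghel
and Stan \cite{AS} proved it for $d\le20$. It fails for $d=21$ and for all
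$d\ge53$ \cite{AAS}, and in these counterexamples $m(\A)$ grows linearly with
$d$. Terao's Conjecture itself fails over $\mathbb F_{121}$ \cite{Ts} and is open
over $\C$. To our knowledge, neither conjecture was known for large $d$ even
when $m(\A)=4$.

\subsection*{Results of the paper}

Our main result treats every value of the maximal multiplicity.

\begin{theorem}\label{thmA}
For every $m$ there is $d_0(m)$ such that every arrangement $\A$ of
$d\ge d_0(m)$ lines with $m(\A)\le m$ satisfies $r(\A)>d/2$. Hence, among the
intersection lattices with multiplicities at most $m$,
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item all but finitely many satisfy Conjecture \ref{C1} and Terao's Conjecture;
\item only finitely many have a free, nearly free or plus-one generated
realization.
\end{enumerate}
\end{theorem}

Here (i) follows from \eqref{eq:nu}, and (ii) holds because those three classes
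have $r(\A)\le d/2$. Theorem \ref{thmA} is a consequence of a sharp estimate.

\begin{theorem}\label{thmB}
If $m(\A)\le m$, with $m$ fixed and $d\to\infty$, then
\[
r(\A)\ge\bigl(\tfrac23-o(1)\bigr)d,\qquad \nu(\A)\ge\bigl(\tfrac1{12}-o(1)\bigr)d^2 .
\]
For $m\ge3$ both constants are optimal.
\end{theorem}

The proof rests on the following fact.

\begin{theorem}\label{thmC}
Under the same assumption, $n_4+n_5+\dots+n_m=o(d^2)$.
\end{theorem}

For real lines this is a problem of Erd\H os, and the real questions of this
kind are the subject of the recent paper \cite{Cub}, which we do not use. No
power of $d$ can be saved in Theorem \ref{thmC}, by \cite{SS}.

We show that quadratically many quadruple points force an additive structure
(Theorem \ref{thm:add}). Degenerations first reduce the problem to a balanced
situation. We then cut the arrangement into cells of bounded size. The main
tools are a doubling property of such complex arrangements
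(Lemma \ref{lem:double}) and a \emph{propagation lemma} (Lemma \ref{lem:prop}),
which carries information from a cell to a much larger one without loss.
Algebraic cells lead to $S$-units, and transcendental cells are excluded by
heights over a function field.

Several ideas are borrowed. Grids and cubics are used as in \cite{ES,GT}, small
dense subconfigurations appear in \cite{So}, the separation of complex
directions goes back to \cite{To}, Lemma \ref{lem:flat} is Elekes's theorem on
rich lines in grids, and Proposition \ref{P:trans} ends with a form of the
determinant method of \cite{BP}.

\begin{remark}
The proof gives no value for $d_0(m)$. It does not settle Terao's Conjecture for
the finitely many exceptional lattices, nor for unbounded multiplicities.
\end{remark}

\subsection*{Conventions}

All fields have characteristic zero, except for residue fields. A
\emph{valuation} is a Krull valuation, possibly trivial, written
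multiplicatively. We work with sequences and pass to subsequences freely. The
symbols $\lesssim$, $\gtrsim$, $\asymp$ hide constants that do not vary along
the sequence. From Section \ref{sec:sys} on, the letter $d$ denotes a vertex.

\section{Numerical and combinatorial preliminaries}

The next inequality is the method of \cite[\S4.1]{AS} with equal weights.

\begin{lemma}\label{lem:BS}
One has $r(\A)\ge\frac23d-2-\frac23\bigl(\sum_{k\ge4}(k-3)^2n_k\bigr)^{1/2}$.
\end{lemma}

\begin{proof}
Put $r=r(\A)$. A relation of degree $r$ gives an injection
$\mathcal O(d-r-2)\to\Omega^1_{\PP^2}(\log\A)$. Blow up the points $p$ of
multiplicity $m_p\ge3$. If $h$ is the local equation at $p$, the logarithmic
forms are generated by $dh/h$ and $(v\,du-u\,dv)/h$. So
$M=(d-r-2)H-\sum(m_p-2)E_p$ injects into the logarithmic cotangent sheaf of the
reduced total transform. By Bogomolov--Sommese vanishing $M$ is not big.
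Subtracting one third of the strict transform of $\A$, we see that
$(\frac23d-r-2)H-\frac23\sum(m_p-3)E_p$ is not big. If the inequality failed,
this class would have positive square and positive degree on $H$, and would be
big.
\end{proof}

\begin{proof}[Theorem \ref{thmC} implies Theorem \ref{thmB}]
Lemma \ref{lem:BS} gives the bound on $r$. Next,
$\tau=\binom d2+\sum\binom{k-1}2n_k\le\frac23d^2+o(d^2)$, as $n_3\le d^2/6$, and
\eqref{eq:nu} gives the bound on $\nu$. For sharpness, dualize a cyclic subgroup
of order $d=3k$ of a smooth cubic. Then $n_3\sim d^2/6$. The three cosets of the
subgroup of order $k$ form a net, so they are three members of a pencil
$\langle F,G\rangle$ of degree $k$. Thus $\nabla F\times\nabla G$ is a relation
of degree $2k-2$.
\end{proof}

We shall use four known results.

\begin{enumerate}[leftmargin=3em]
\item[(ST)] $P$ points and $Q$ lines of a plane in characteristic zero have
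$O((PQ)^{2/3}+P+Q)$ incidences \cite{To}.
\item[(En)] Let $G$ be a finite set of maps $x\mapsto\lambda x+t$ with
$\lambda\ne0$. Suppose that at most $M_1$ of the points $(\lambda,t)$ lie on a
vertical line, and at most $M_2$ on any other line. Then
$g_1^{-1}g_2=g_3^{-1}g_4$ has $O(M_1^{1/2}|G|^{5/2}+M_2|G|^2)$ solutions in $G$
\cite{PRRW}.
\item[(Rk)] Let a complex matrix have $N$ columns, at most three nonzero
entries in each row and at least $k$ in each column. If the supports of two
columns share at most one row, its kernel has dimension at most $(3N/2k)^2$
\cite{BDWY}.
\item[(Mx)] Let $E\subset F$ be finite multisets in $\R^4$ and $\lambda>0$. Only
$O(\lambda|F|)$ points of $E$ are the centre of a closed ball $\Ba$ with
$|E\cap\Ba|<\lambda|F\cap\Ba|$. Only $O(|E|/\lambda)$ points of $F$ are the
centre of a closed ball with $|E\cap\Ba|>\lambda|F\cap\Ba|$. Both follow from
the Besicovitch covering theorem.
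\end{enumerate}

\section{Systems of quadruple points}\label{sec:sys}

A \emph{system} $T$ is a finite set of \emph{edges}
$(a,b,c,d)\in A\times B\times C\times D$, any two of which share at most one
vertex. The four \emph{classes} are disjoint, every vertex lies on an edge, and
$n$ is the number of vertices. A \emph{family} is a sequence of systems with
$n\to\infty$ and $|T|\gtrsim n^2$. A \emph{subfamily} is a family of subsystems
of its members. These may be much smaller than the members containing them.

A \emph{representation} assigns pairwise independent vectors $p_x$ to the
vertices, so that each edge spans a two-dimensional space and different edges
span different spaces. Each edge then has a relation
\begin{equation}\label{eq:rel}
g_ap_a+g_bp_b+g_cp_c=0
\end{equation}
with nonzero coefficients, which depend on the edge. A \emph{solution} is a
scalar function $u$ on the vertices that satisfies, on each edge, all linear
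relations among its four vectors. On an edge, a solution vanishes at all
vertices or at most one. We write $u^a=g_au(a)$ and $u^c=g_cu(c)$. The solutions
form a space $V(T)$, and evaluation is a representation in $V(T)^*$ with the same
relations.

Three general solutions give a \emph{planar} representation. In suitable
coordinates $p_x$ is then proportional to $(1,s_x,t_x)$. We identify the vertex
$x$ with the affine line of slope $s_x$ and intercept $t_x$, and an edge with the
common point of its four lines.

A system is \emph{additive} if there are an abelian group whose finite subgroups
are cyclic, and a map $\varphi$ from $A\cup B\cup C$ to it, injective on each
class, with $\varphi(a)+\varphi(b)+\varphi(c)=0$ on every edge.

\begin{theorem}\label{thm:add}
Every family of represented systems has a subfamily of additive systems.
\end{theorem}

This is proved in Sections \ref{sec:first}--\ref{sec:prop}. We first record three
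counting principles.

\begin{lemma}\label{lem:count}
The following hold in a family.
\begin{enumerate}[leftmargin=3em]
\item[\textnormal{(H)}] If the vertices are labelled and $\gtrsim n^2$ edges
contain two vertices with the same label, then one label serves for
$\gtrsim n^2$ of these edges. The same holds for integer labels that differ by
$O(1)$.
\item[\textnormal{(T)}] If each label occurs on only $O(n)$ edges, then the labels
are distinct on a subsystem with $\gtrsim n^2$ edges.
\item[\textnormal{(P)}] Partition the edges into groups
$T_\beta\subset A_\beta\times B_\beta\times C_\beta\times D_\beta$. Put
\[
v_\beta=|A_\beta||B_\beta|+|B_\beta||C_\beta|+|A_\beta||C_\beta|+|D_\beta||Z_\beta|,
\]
where $Z$ is one of $A,B,C$. If $\sum v_\beta\lesssim n^2$, then all but
$O(\eta n^2)$ edges lie in \emph{dense} groups, those with
$|T_\beta|\ge\eta v_\beta$. The four sets of a dense group have comparable sizes,
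so dense groups of growing size form a subfamily.
\end{enumerate}
\end{lemma}

\begin{proof}
For (H), labels carried by fewer than $\eta n$ vertices account for $O(\eta n^2)$
pairs. For (T), labels carried by more than $k$ vertices occur on $O(n^2/k)$
edges. Discard these, and the at most $kn$ other edges with a repeated label.
Then keep one random vertex for each label. For (P), note that $|T_\beta|$ is at
most the product of any two of the four sizes.
\end{proof}

\begin{lemma}\label{lem:grid}
Fix $h$. In an additive family there are $\gtrsim n^3$ triples
$(\alpha,\beta,u)$, with $u$ of order greater than $2h$, such that for all
$0\le i,j\le h$ some edge has $\varphi(a)=\alpha+iu$ and $\varphi(b)=\beta+ju$.
\end{lemma}

\begin{proof}
Identify vertices with their images. By the Balog--Szemer\'edi--Gowers theorem
\cite{TV}, there is a set $A'\subset A$ of $\gtrsim n$ vertices of degree
$\gtrsim n$ with $|A'-A'|\lesssim n$. If $b$ has $\gtrsim n$ edges meeting $A'$,
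then $A'+b$ contains $\gtrsim n$ elements of $-C$. Only $O(1)$ such translates can
be disjoint, so these $b$ lie in $O(1)$ translates of $A'-A'$. By the
Green--Ruzsa form of Freiman's theorem \cite{GR}, $\gtrsim n^2$ edges therefore
lie over a translate of $P\times P$, for a symmetric coset progression $P$ of
bounded rank and size $\asymp n$.

Fix a large $N$, and let $P_N$ be $P$ with its side lengths divided by $N$. Then
$|P_N|\gtrsim_Nn$, and only $O_N(1)$ elements have order at most $2hN$. Choose
$(\alpha,\beta)$ in the same translate of $2P\times2P$, and $u\in P_N$, at random.
The expected density of edges in $\{(\alpha+iu,\beta+ju):0\le i,j<N\}$ is bounded
below independently of $N$. By the multidimensional Szemer\'edi theorem
\cite{FK}, a positive proportion of these sets contain a homothetic copy of
$\{0,\dots,h\}^2$ made of edges. Each copy is counted $O_N(1)$ times.
\end{proof}

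\begin{proof}[Theorem \ref{thm:add} implies Theorem \ref{thmC}]
Suppose that Theorem \ref{thmC} fails. Colouring the lines at random with four
colours gives a family. We view its vertices as points of the dual plane, at
most $m$ of them collinear. Applying Theorem \ref{thm:add} twice, we may assume
that it is additive for $(A,B,C)$ and also for $(A,B,D)$.

Take $h=20m$. A triple from Lemma \ref{lem:grid} gives a \emph{grid} of distinct
points in which $a_i,b_j,c_{i+j}$ are collinear, on distinct lines. The points
\[
a_i,a_{i+1},a_{i+2},\quad b_j,b_{j+1},b_{j+2},\quad c_{i+j+1},c_{i+j+2},c_{i+j+3}
\]
are the intersection of two triples of lines. By Chasles's theorem, a cubic
through eight of them contains the ninth. Take a cubic through
$a_0,\dots,a_3,b_0,b_1,b_2,c_1,c_2$. It contains $c_3$. For $k=3,4,\dots$, the
choices $(i,j)=(k-2,0),(0,k-2),(1,k-2),(k-1,0)$ show in turn that it contains
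$c_{k+1},b_k,c_{k+2},a_{k+1}$. So it contains $a_i,b_i,c_i$ for $1\le i\le h$.
The cubic is irreducible. Otherwise its linear components, which carry at most
$3m$ vertices, would meet each of the $h/2$ disjoint triples $a_i,b_i,c_{2i}$.

In particular $(\alpha,u)$ determines the cubic. There are at most $n^2$ pairs
$(\alpha,u)$, so we may keep only those that occur with $\gtrsim n$ values of
$\beta$. Their cubics contain $\gtrsim n$ vertices each, hence are $O(1)$ in
number by B\'ezout's theorem. Thus one cubic $\Gamma$ serves for $\gtrsim n^3$
grids, and $\gtrsim n^2$ edges have $a,b,c\in\Gamma$. These edges contain a grid
for $(A,B,D)$. Its cubic shares at least ten points with $\Gamma$, so equals
$\Gamma$. Now $\Gamma$ contains four collinear points, which is absurd.
\end{proof}

\section{First restrictions on a counterexample}\label{sec:first}

From now on we fix a represented family with no additive subfamily.
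\emph{All systems below are subsystems of its members.} We shall also consider
other representations of them. Every represented system has a representation
over $\C$.

\subsection{Separation and doubling}

\begin{lemma}\label{lem:sep}
Let a family have planar representations over algebraically closed fields,
equipped with real absolute values or with valuations. On a subfamily, in
suitable affine coordinates, the slopes of $a,b,c$ on every edge have pairwise
chordal distance $\gtrsim1$. For valuations, their residues in $\PP^1$ are
distinct.
\end{lemma}

\begin{proof}
Fix a large $R$ and put $\ord x=\lfloor\log|x|\rfloor$. For valuations, read
$\ord x=|x|$, read $|x|\asymp|y|$ as equality and $|x|\le|y|/R$ as $|x|<|y|$.
Choose the line at infinity generally, so that all slopes are distinct.

Fix a small $\eta$. Let $\rho(x)$ be the least radius of a closed disc about
$s_x$ that contains $\eta n$ slopes. On most edges $|s_x-s_y|\ge\rho(x)$ for all
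$x\ne y$. Choosing disjoint discs greedily by increasing radius, we find at most
$1/\eta$ centres such that each $s_x$ is within $2\rho(x)$ of one. After
translating slopes and permuting $A,B,C$, we thus have $\gtrsim n^2$ edges on
which $s_a,s_b$ is the closest pair among $s_a,s_b,s_c$, and
$|s_a|\le|s_b|\asymp|s_a-s_b|$. If $|s_a|$ or $|s_c|$ is comparable to $|s_b|$ on
$\gtrsim n^2$ of them, then (H) lets us scale to $|s_b|\asymp1$, and we are
done. So assume that on every edge
\[
|s_a|\le|s_b|/R,\qquad |s_b|\le|s_c|/R .
\]

There are $\gtrsim n^4$ triples of edges $z,P,Q$ on a common line $b$. Name them
so that $P,Q$ have the closest abscissae. For some lines $a_0\in A$, $c_0\in C$,
there are $\gtrsim n^2$ edges $z$ that occur with $P\in a_0$ and $Q\in c_0$. Put
the origin of the coordinates $(X,Y)$ at $a_0\cap c_0$, and set
$\xi=X-Y/s_{c_0}$, $\upsilon=Y-s_{a_0}X$. At such an edge,
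\[
\upsilon=(s_b-s_{a_0})(X_z-X_P),\qquad \xi=(1-s_b/s_{c_0})(X_z-X_Q),
\]
so $|\upsilon|\asymp|s_b||\xi|\neq0$. In the coordinates $(\xi,\upsilon)$, the
line $a$ has slope $\lesssim|s_b|/R$ in absolute value, and $c$ has slope
$\gtrsim R|s_b|$. Hence the $\upsilon$-intercept of $a$ has size
$\asymp|\upsilon|$, and the $\xi$-intercept of $c$ has size $\asymp|\xi|$.

Label $a$ and $c$ by $\ord$ of these intercepts, and $b$ by $\ord s_b$. On
$\gtrsim n^2$ edges, the label of $a$ is the sum of the other two plus a fixed
constant. In the equation $\lambda\xi+\mu\upsilon=\nu$ of $d$, the two largest
terms are comparable. So we may also assume that $d$ determines the label in one
fixed class. Group the edges by their three labels; then (P) applies. If
$\gtrsim n^2$ edges lay in groups of bounded size, (T) would give an additive
subfamily. So there are dense groups of growing size. On each of them
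$\ord s_b$ is constant, and we scale to $|s_b|\asymp1$.
\end{proof}

Over $\C$, let $\Ba(z,\rho)$ be a closed Euclidean ball in $\C^2$. Let
$N(z,\rho)$ count the lines of the system that meet it, and $N_A(z,\rho)$ those
of class $A$, and so on.

\begin{lemma}\label{lem:double}
A family with planar representations over $\C$ has a subfamily with the following
properties, in suitable coordinates. The slopes are bounded, and slopes from
different classes among $A,B,C$ differ by $\gtrsim1$. There are a constant $L$
and a set $T^\circ$ of $\gtrsim n^2$ edges such that, for $z\in T^\circ$ and
$\rho\ge0$,
\begin{equation}\label{eq:double}
N(z,2\rho)\le L\min\{N_A(z,\rho),N_C(z,\rho)\},\qquad N(z,0)\le L .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sep} we may assume that the slopes of each class lie in a
bounded disc of radius $\eta$. The discs of $A,B,C$ are separated, and that of $D$
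is separated from that of $A$ or of $C$. Two lines from separated classes that
meet $\Ba(z,\rho)$ cross in $\Ba(z,C_0\rho)$. Here $C_0\ge1$ is independent of
$\eta$, and we take $\eta=1/(8C_0^2)$.

Apply (Mx) on every line of a class $Z$, comparing its edges with its crossings
with a separated class $Z'$. For all but a small proportion of the edges $z$ and
for all $\rho$, the $Z$-line through $z$ has $\gtrsim N_{Z'}(z,\rho)$ edges in
$\Ba(z,C_0\rho)$. These edges have distinct lines in the other classes. So on a
set $T_1$ of most edges
\begin{equation}\label{eq:compare}
N(z,\rho)\lesssim N_B(z,C_0\rho),\qquad
N_B(z,\rho)\lesssim\min\{N_A(z,C_0\rho),N_C(z,C_0\rho)\}.
\end{equation}
By (Mx) again, for most $z\in T_1$ and all $\rho$, the line $a$ through $z$ has
$\gtrsim N_B(z,\rho)$ edges of $T_1$ in $\Ba(z,C_0\rho)$. A fixed proportion of
them lie in one disc of radius $\eta\rho$; let $z'$ be one of these. Then
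$N_B(z',2\eta\rho)\gtrsim N_B(z,\rho)$. By \eqref{eq:compare} at $z'$, there are
$\gtrsim N_B(z,\rho)$ lines of $A$ within $2C_0\eta\rho$ of $z'$. Their slopes are
within $2\eta$ of $s_a$, so they pass within $4C_0\eta\rho=\rho/(2C_0)$ of $z$.
Therefore $N(z,2\rho)\lesssim N_B(z,2C_0\rho)\lesssim N_A(z,\rho)$, and likewise
for $C$. Finally $\sum_zN_A(z,0)N_C(z,0)\le n^2$, so $N(z,0)$ is bounded on most
of these edges.
\end{proof}

Call $a\cap c$, for $(a,c)\in A\times C$, a \emph{crossing}, counted with
multiplicity. For $z\in T^\circ$, \eqref{eq:double} shows that $\Ba(z,\rho)$
contains $\gtrsim N(z,\rho)^2$ crossings, and $\gtrsim N(z,\rho)$ crossings on
each of the lines $a,c$ through $z$.

Take the dyadic cubes of $\C^2=\R^4$, up to some very large size, and translate
them at random. For $L<K\le n$, let $\rho_K(z)$ be the least $\rho$ with
$N(z,\rho)\ge K$. The \emph{$K$-cubes} are the maximal cubes met by at most $K$
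lines. Call $z\in T^\circ$ \emph{$\beta$-padded} if its $K$-cube contains
$\Ba(z,\beta\rho_K(z))$. This $K$-cube contains every cube through $z$ of diameter
less than $\rho_K(z)$. So $z$ is padded with probability $1-O(\beta)$. By
\eqref{eq:double} we have $N(z,\beta\rho_K(z))\gtrsim_\beta K$. Counting crossings
gives
\begin{equation}\label{eq:cubes}
\#\{K\text{-cubes containing a $\beta$-padded edge}\}\lesssim_\beta n^2/K^2 .
\end{equation}

\begin{corollary}\label{cor:cut}
For every family there is $\eta>0$ such that, for every large $K$, infinitely many
members have a subsystem with at most $K$ vertices and at least $\eta K^2$ edges.
\qed
\end{corollary}

\subsection{Degenerations}

\begin{lemma}\label{lem:red}
Let a family be represented over algebraically closed valued fields of residue
characteristic zero. A subfamily has planar representations, with the same
relations up to rescaling the vectors, whose vectors are integral and reduce to
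representations over the residue fields.
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:sep} and a random partition of the residue slopes. We may then
assume that no residue slope occurs in two of $A,B,C$, and that $D$ shares none
with one of these classes. Suppose that the conclusion fails.

Take the smallest closed ball containing more than half of the edges. Let
$\rho_0$ be its radius, and put the origin at one of its edges. For a point or a
line $x$, let $\rho(x)$ be the maximum of $\rho_0$ and the distance from $x$ to the
origin. The open balls with centre $z$ and radius $\rho(z)$ are called
\emph{blocks}. They partition the plane, and \emph{no block contains more than
half of the edges}.

On an edge $z$, at least two of $a,b,c$ have $\rho=\rho(z)$. By (H), any
$\gtrsim n^2$ edges therefore include $\gtrsim n^2$ with the same value of
$\rho$. After scaling this value to $1$, their blocks are points of the residue
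plane. If $\gtrsim n^2$ edges lay in blocks with $O(1)$ edges, we could keep one
edge in each block and apply (T) to the reductions of the lines. This would give
the conclusion. So, by (P), nearly all edges lie in dense blocks of growing size.
Here $A_\beta$ is the set of lines of $A$ that meet the block $\beta$, and so on.
The same is true in every subfamily.

Put $\Delta(T)=|T|/(|A||B||C|)^{2/3}\le1$, and let $\Delta^*$ be the supremum of
$\limsup\Delta$ over all subfamilies. Fix a small $\eps$. Pass to a subfamily with
$\Delta\ge(1-\eps)\Delta^*$ in which the vertices of $A$ have degree $\gtrsim n$.
Write $a_\beta=|A_\beta|/|A|$, and so on. Since large dense blocks form
subfamilies,
\begin{equation}\label{eq:extremal}
|T_\beta|\le(1+3\eps)(a_\beta b_\beta c_\beta)^{2/3}|T|
\end{equation}
for a set of large dense blocks containing all but $\eps|T|$ edges. We consider
only these blocks. Below, $\approx$ means equality up to an error that tends to
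zero with $\eps$. Each of $\sum a_\beta b_\beta$, $\sum b_\beta c_\beta$,
$\sum a_\beta c_\beta$ is at most $1$.

\emph{Step 1: on some subfamily, all lines of $A$ have the same residue slope.}
Suppose not. Assume first that $\gtrsim n^2$ edges lie in blocks with
$a_\beta=o(1)$. We may take these blocks to be points of one residue plane. Give
the point $\beta$ the weight $|A_\beta|$, and give a residue line the number of
lines of $A$ that reduce to it. For powers of two $w,W$, let $N_w$ lines and $M_W$
points have weights in $[w,2w)$ and $[W,2W)$. Then $\sum wN_w\le n$,
$\sum W^2M_W\lesssim n^2$, and $W=o(n)$. By (ST), the number of edges whose line $a$
and block $\beta$ have $w\le\eta W$ is
\[
\lesssim\sum_{w\le\eta W}wW\bigl((N_wM_W)^{2/3}+N_w+M_W\bigr)
\lesssim\bigl(\eta^{1/3}+o(1)\bigr)n^2 .
\]
For the first term, write it as $(w/W)^{1/3}(wN_w)^{2/3}(W^2M_W)^{2/3}$ and sum
first with $w/W$ fixed. At a given block, only $O(1/\eta)$ residue lines have
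$w>\eta W$. So in some large dense block a fixed proportion of the edges have the
same reduction of $a$, against our supposition.

Hence all but $2\eps|T|$ edges lie in $O(1)$ blocks. A line meeting two of them has
one of $O(1)$ residue slopes, so only $o(n)$ lines of $A$ do so. Thus
$\sum a_\beta\le1+o(1)$ over these blocks. By H\"older's inequality,
$\sum(a_\beta b_\beta c_\beta)^{2/3}\le(\sum a_\beta^2)^{1/3}$ over any set of
blocks. With \eqref{eq:extremal}, this shows that one block has $a_\beta\approx1$
and contains nearly all edges, a contradiction.

\emph{Step 2.} Repeat Step 1 for $B$ and $C$, and make the extremal choice again.
We may assume that the residue slopes of $A,B,C$ are $0,1,-1$. By
\eqref{eq:extremal} and near equality in the inequality of means, the four measures
$a_\beta b_\beta$, $b_\beta c_\beta$, $a_\beta c_\beta$, $|T_\beta|/|T|$ have mass
$\approx1$ and mutual $\ell^1$-distances $\approx0$. So for most lines $a$,
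\begin{equation}\label{eq:along}
\textstyle\sum_{\beta\text{ meets }a}b_\beta\approx1,\qquad
\sum_{\beta\text{ meets }a}|b_\beta-c_\beta|\approx0,
\end{equation}
and similarly for the other two classes.

The sets $\mathfrak m_\rho=\{|t|<\rho\}$ form a chain of $\Q$-subspaces of the
field. So we can order its additive group in such a way that those which occur
are convex. Order each class by intercepts. For the block of $(X,Y)$, the sets
$A_\beta,B_\beta,C_\beta$ consist of the lines with intercept congruent to $Y$,
$Y-X$, $Y+X$ modulo $\mathfrak m_\rho$. They are therefore intervals. Rescale each
class to $[0,1]$, and let $m_A,m_B,m_C$ be the midpoints of these intervals.

Along a line $a$, the intervals $B_\beta$ are disjoint, as are the $C_\beta$, and
they come in opposite orders. So \eqref{eq:along} gives $m_B+m_C\approx1$. Along
$b$ and along $c$ the orders agree, which gives $m_A\approx m_C$ and
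$m_A\approx m_B$. Thus $m_B\approx1/2$ for blocks of total measure $\approx1$.
Along most lines $a$, disjoint intervals with midpoints $\approx1/2$ now cover
nearly all of $[0,1]$. So one block has $b_\beta\approx c_\beta\approx1$, and it
contains nearly all edges. This is again a contradiction.
\end{proof}

Call a class \emph{flat} if some solution vanishes on it and nowhere else.

\begin{lemma}\label{lem:flat}
No family has representations in which two of $A,B,C$ are flat.
\end{lemma}

\begin{proof}
Say $A$ and $B$ are flat. Use the two solutions and a general third one as
coordinates. The vertices of $A$ and $B$ become distinct points $(0:1:\alpha)$ and
$(1:0:\beta)$. The vertices $c$ give distinct affine maps $g_c$, with
$\beta=g_c(\alpha)$ on every edge. Keep only the $c$ of degree $\gtrsim n$. By
Cauchy--Schwarz, for $\gtrsim n^2$ pairs the graph of $g_c^{-1}g_{c'}$ contains
$\gtrsim n$ points of $A\times A$. By (ST) there are $O(n)$ such graphs. So the
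equation in (En) has $\gtrsim n^3$ solutions, and $\gtrsim n$ of the $g_c$ have
parallel or concurrent graphs. On their edges $\beta=\lambda\alpha+t_c$, or
$\beta-\beta_0=\lambda_c(\alpha-\alpha_0)$. Either relation gives an additive
subfamily.
\end{proof}

Replace our family by a represented subfamily with the largest possible number of
flat classes among $A,B,C$. We take it over $\C$, and name the classes so that the
flat one, if any, is $B$. A representation of a subsystem is \emph{admissible} if
$B$ is flat in it, in case $B$ is flat in the chosen one. Otherwise every
representation is admissible.

\begin{proposition}\label{P:bal}
For every $\eps>0$ there is $N_0$ with the following property. Let $u$ be a
solution of an admissible representation of a system with at most $N$ vertices,
where $N\ge N_0$. Then all but $\eps N^2$ edges satisfy
\begin{enumerate}[label=\textnormal{(\roman*)}]
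\item $|u^a|=|u^c|$, for any given valuation of residue characteristic $0$ or
greater than $N_0$;
\item $|u^a|/N_0\le|u^c|\le N_0|u^a|$, for the usual absolute value, if the field
is $\C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Otherwise the exceptional edges form a family. On it, say, $|u^a|<|u^c|$ with
residue characteristics zero or tending to infinity, or else $|u^a/u^c|\to0$ over
$\C$. Apply Corollary \ref{cor:cut}. For fixed $K$ one combinatorial type of
subsystem occurs infinitely often, and we take the ultraproduct of its
representations. In (ii) we use the valuation whose ring consists of the bounded
elements. Letting $K$ grow, we obtain a family, admissibly represented over valued
fields of residue characteristic zero, with $|u^a|<|u^c|$ on every edge.

After Lemma \ref{lem:red}, all three-term relations on edges have unit
coefficients. Hence $|u(a)|<|u(b)|=|u(c)|=|u(d)|$. By (H) we may assume that the
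common value is $1$. The reduction of $u$ makes $A$ flat. If $B$ was flat, it
stays flat by the same argument. This contradicts maximality.
\end{proof}

\begin{lemma}\label{lem:curve}
No family has admissible planar representations over $\C$ in which the points
$p_a$, $a\in A$, lie on curves of bounded degree. The same holds for $C$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:double}. By (Mx), applied to edges and crossings, some
$z\in T^\circ$ has $\gtrsim N(z,\rho)^2$ edges in $\Ba(z,\rho)$ for every $\rho$.
Make $z$ the origin. Write the curve as $\sum_i\lambda_i\phi_i(s)t^i=0$, where
$\lambda_i\ne0$ and each polynomial $\phi_i$ has norm one.

By \eqref{eq:double} we can choose any fixed number of radii
$\rho_1<\rho_2<\cdots$ with $N(z,\rho_{j+1})/N(z,\rho_j)\to\infty$, and then
$\rho_{j+1}/\rho_j\to\infty$. For some $j$, the interval
$[\rho_{j-1},\rho_{j+2}]$ contains none of the numbers
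$|\lambda_i/\lambda_k|^{1/(k-i)}$. On nearly all edges in $\Ba(z,\rho_{j+1})$ we
have $\rho_j\lesssim|t_a|\lesssim\rho_{j+1}$. In this range one term $\lambda_it^i$
is much larger than the others, so $\phi_i(s_a)\to0$. Hence $s_a\to s_0$ uniformly
on a subfamily. The solution $u=s-s_0$, for the vectors $(1,s,t)$, has
$u^a/u^c\to0$ there. This contradicts Proposition \ref{P:bal}(ii).
\end{proof}

\section{Cells}\label{sec:cells}

For a system $Y$ put $U(Y)=A\cup C$. A set of vertices \emph{cuts} an edge if it
contains exactly one of $a,c$. A \emph{$(K,\gamma)$-cell} is a nonempty system $Y$
with at most $K$ vertices, all of degree at least $\gamma K$, in which every
$\Sigma\subset U(Y)$ with $|\Sigma|\le|U(Y)|/2$ cuts at least $\gamma K|\Sigma|$
edges.

\begin{lemma}\label{lem:cells}
Let $0<\mu<1$ and $\gamma=\mu^3/4$. After deleting at most $3\mu K^2$ edges, a
system with at most $K$ vertices is a union of $(K,\gamma)$-cells with disjoint
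sets $U$.
\end{lemma}

\begin{proof}
Among collections of subsystems $Y$ with disjoint sets $U(Y)$, maximize
\[
\textstyle\sum_Y\bigl(|Y|-\mu K|U(Y)|-\mu|U(Y)|^2-\gamma K|B(Y)\cup D(Y)|\bigr).
\]
Comparison with the whole system bounds the loss. Comparison with the deletion of
a vertex gives degrees at least $\mu K$ in $U(Y)$, and at least $\gamma K$
elsewhere. This settles the sets with $|\Sigma|\le\mu K/2$. For larger $\Sigma$,
comparison with splitting $Y$ along $\Sigma$ shows that at least
$2\mu|\Sigma|^2-\gamma K^2\ge\gamma K|\Sigma|$ edges are cut.
\end{proof}

\begin{lemma}\label{lem:maj}
For $0<\eps<\gamma/10$ there is $N_1$ with the following property. Let $Y$ be an
admissibly represented $(K,\gamma)$-cell with $K\ge N_1$, and let $u_0$ be a nowhere
vanishing solution. Fix a valuation of residue characteristic $0$ or greater than
$N_1$. For every $u\in V(Y)$, the function $|u/u_0|$ takes one value $\|u\|_Y$ on
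all but $\eps K$ vertices of $U(Y)$, and $\|\cdot\|_Y$ is a norm. In particular, a
hyperplane of $V(Y)^*$ contains at most $\eps K$ vertices of $U(Y)$.
\end{lemma}

\begin{proof}
By Proposition \ref{P:bal}, applied to $u$ and $u_0$, the function $|u/u_0|$ agrees
at $a$ and $c$ on all but $\eps\gamma K^2/2$ edges. So its level sets of size at most
$|U(Y)|/2$ have total size at most $\eps K$. The ultrametric inequality follows. If
$u\ne0$, it is nonzero at a vertex of $B\cup D$. Each of the edges there, at least
$\gamma K$ in number, contains a vertex of $U(Y)$ where $u\ne0$. So $\|u\|_Y\ne0$.
For the last assertion use the trivial valuation.
\end{proof}

A cell $Y$ contained in a cell $X$ is \emph{tied} to $X$ if $\|u\|_Y=\|u\|_X$ for
all $u\in V(X)$. This is required for every admissible representation of $X$, every
nowhere vanishing $u_0\in V(X)$, and every valuation allowed in
Lemma \ref{lem:maj}. Restriction $V(X)\to V(Y)$ is then injective. A represented
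system $Y$ is \emph{algebraic} if its points in $\PP(V(Y)^*)$ have algebraic
coordinates in some basis. The next two propositions will dispose of algebraic and
of non-algebraic cells.

\begin{proposition}\label{P:units}
Let $k$ be a number field and $S$ a finite set of places containing the archimedean
ones. No family has representations over $k$ in which all coefficients in
\eqref{eq:rel} are $S$-units.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:sep} successively at each $v\in S$. Separated slopes give
numbers $\psi_v(x)$ such that $\log|g_x|_v+\psi_v(x)$ has the same value, up to
$O(1)$, for $x=a,b,c$ on every edge. We normalize the absolute values by the product
formula. Subtracting the mean over $v$, we may then assume that
$\sum_{v\in S}\psi_v(x)=0$. By Dirichlet's theorem there are $S$-units $e_x$ with
$\log|e_x|_v=\psi_v(x)+O(1)$. After replacing $p_x$ by $p_x/e_x$, the ratios
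$g_b/g_a$ and $g_c/g_a$ lie in a finite set. So one fixed relation
$p_a+\lambda p_b+\mu p_c=0$ holds on a subfamily, which is additive.
\end{proof}

\begin{proposition}\label{P:trans}
Fix $\gamma,\eps,K$ as in Lemma \ref{lem:maj}, and $\ell_0,\eta>0$. For large $K'$
the following is impossible. A $(K',\gamma)$-cell $X$ has an admissible
representation with $\dim V(X)\le\ell_0$. It contains $\eta K'^2$ edge-disjoint
$(K,\gamma)$-cells $Y$, each non-algebraic, tied to $X$, and with $V(X)\to V(Y)$
bijective.
\end{proposition}

\begin{proof}
Suppose that such $X$ exist with $K'\to\infty$. Put $V=V(X)$, and regard the $p_x$
as vectors of $V^*$.

\emph{Step 1: a function field.} On each edge of $Y$ take the relations among
$a,b,c$ and among $a,c,d$. Rescale vectors and relations so that the coefficients
along a spanning tree of their incidence graph equal $1$. The other coefficients,
the \emph{invariants} of $Y$, are alternating products of the original coefficients
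around cycles. They determine $V(Y)$, so one of them is transcendental.

We may assume that the field is finitely generated. Let $k$ be the algebraic closure
of the field generated by all but one member of a general transcendence basis. Our
finitely many transcendental invariants stay transcendental over $k$. So we may work
over the function field of a curve over $k$. Let $v$ run over its places, and put
$h(f_1:\dots:f_j)=\sum_v\log\max_i|f_i|_v$. Let $w(Y)>0$ be the sum of $h(1:f)$ over
the invariants $f$ of $Y$.

\emph{Step 2: heights.} By Cramer's rule, $V(Y)$ has a basis whose values at the
vertices of $Y$ are bounded-degree polynomials in the invariants. Let $|\cdot|_{Y,v}$
be the maximum norm in this basis, and let $u_Y$ be a general $k$-linear combination
of the basis. Every nonzero minor $f$ of the matrix of values, and every value $f$ of
$u_Y$ on $Y$, has $\sum_v\bigl|\log|f|_v\bigr|\lesssim w(Y)$.

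Choose $Y_0$ with the least $w$, and let $\|\cdot\|_v$ be the norm of $X$ for
$u_0=u_{Y_0}$. As $Y$ is tied to $X$, we have $\|u\|_v/\|u_Y\|_v=|u(x)/u_Y(x)|_v$ on a
set of vertices of $Y$ that spans $V^*$. Hence $\|\cdot\|_v/\|u_Y\|_v$ and
$|\cdot|_{Y,v}$ agree up to factors whose logarithms have sum $O(w(Y))$. Comparing $Y$
with $Y_0$, we see that the matrix $P$ of the change of basis has
$h(P)+h(P^{-1})\lesssim w(Y)$.

Let $h(x)$ be the height of $p_x$ in the basis of $Y_0$. Then $h(x)\lesssim w(Y)$ for
every vertex $x$ of $Y$. Conversely $w(Y)\lesssim\max_{x\in Y}h(x)$, as the invariants
are ratios of products of minors. A vertex is the intersection of the spans of two of
its edges. So a vertex of largest height in $Y$ shares an edge with a vertex of at least
a quarter of its height. By (H) there is a number $H$ with $w(Y)\asymp H$ for
$\gtrsim K'^2$ cells.

\emph{Step 3: collisions.} Using the dual norms, put
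\[
\chi_v(x,y)=\log\frac{\|p_x\|_v\|p_y\|_v}{\|p_x\wedge p_y\|_v}\ge0,\qquad
\chi=\sum_v\chi_v .
\]
If $h(x),h(y)\lesssim H$, then $\chi(x,y)\lesssim H$. Wedging \eqref{eq:rel} with $p_c$
gives
\[
\log\|g_ap_a\|_v-\log\|g_bp_b\|_v=\chi_v(a,c)-\chi_v(b,c),
\]
and similarly for the other pairs and relations. The norms of the vectors cancel around
a cycle. So some edge of $Y$ contains vertices $x\in U(Y)$ and $y$ with
$\chi(x,y)\gtrsim w(Y)$. Therefore $\gtrsim K'$ vertices $x$ of one class, say $A$, each
have $\gtrsim K'$ partners $y$ with $\chi(x,y)\asymp H$. All these vertices have height
$O(H)$.

We claim that, uniformly in $v$ and $x$, only $o(K')$ vertices have the same reduction
as $x$ for the norm $\|\cdot\|_v$. Apply Lemma \ref{lem:maj} to $X$, with $\eps\to0$, to
an orthonormal basis and one further solution. It shows that a hyperplane of the
reduction contains $o(K')$ vertices of $U(X)$. If the claim failed, $\gtrsim K'^2$ edges
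would contain a vertex with the same reduction $\bar x$. On nearly all of them
$\bar a\neq\bar x$, and then $\bar c$ lies on the line $\bar a\bar x$. As $\dim V\ge3$,
this leaves $o(K')$ edges for each $a$, a contradiction.

\emph{Step 4: interpolation.} Fix a large even $e$ and put $M=e^2/4$. Choose
$y_1,\dots,y_M$ independently at random among the partners. For $t\ge0$, the probability
$\pi$ that $\chi_v(x,y_1)>t$ is $o(1)$, by the claim. So this inequality holds for some
$y_i$ with probability at least $M\pi/2$. (We put $\chi_v(x,x)=0$.) Thus
$Z(x)=\sum_v\max_i\chi_v(x,y_i)$ has expectation $\gtrsim MH$, and always
$Z(x)\lesssim MH$. Fix a choice for which $Z(x)\gtrsim MH$ on a set $A'\subset A$ of
$\gtrsim K'$ of our vertices. The constants here do not depend on $e$.

Let $u_1,u_2,u_3$ be general $k$-linear combinations of the basis of $Y_0$. They give a
planar representation. Let $W$ be the space of forms of degree $e$ in three variables that
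vanish at the $y_i$. It has dimension $q\ge M$ and height $O(MeH)$. For $G\in W$,
\[
|G(p_x)|_v\le|G|_v\,\bigl(\max_j\|u_j\|_v\,\|p_x\|_v\bigr)^e
\exp\bigl(-\max_i\chi_v(x,y_i)\bigr).
\]
Suppose that no nonzero $G\in W$ vanishes on $A'$. Then $\det(G_i(p_{x_j}))\ne0$ for a basis
of $W$ and some $x_1,\dots,x_q\in A'$. The product formula gives
\[
0\le O(MeH)+O(qeH)-\textstyle\sum_jZ(x_j),
\]
so $M\lesssim e$. This is false for large $e$. Hence $A'$ lies on a curve of degree $e$. The
edges through $A'$ form a family. Embedding the field in $\C$, we contradict
Lemma \ref{lem:curve}.
\end{proof}

\section{Propagation between scales}\label{sec:prop}

Apply Lemma \ref{lem:double} to the chosen complex representations. The function
$N(z,\rho)$ always counts the lines of the resulting system $T$. We write $T^\circ$ and $L$
as there.

\subsection{The construction}

The \emph{type} of an algebraic system $Y$ is its configuration in $\PP(V(Y)^*)$, up to
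projective equivalence. There are countably many types. For a random translation of the
cubes and a random $z\in T^\circ$, the $K$-cube of $z$ contains at most $2^{K^2}$ subsystems
of $T$. Pass to a subsequence along which, for every $K$ and every type, the probability that
this type occurs converges. For fixed $K$ the limits have a finite sum. So, given $\beta>0$,
there are a finite set $\G_K$ of types, and finite sets $\G_{K,n}$ that increase slowly with
$n$ to the set of all types, such that with probability at least $1-\beta$
\begin{equation}\label{eq:tight}
\text{no subsystem in the $K$-cube of $z$ has type in }\G_{K,n}\setminus\G_K .
\end{equation}

We now fix constants. First take a small $\kappa$, depending on the constants in
Lemma \ref{lem:double}, and put
\[
\theta=\kappa/(4L^3),\qquad\delta=\theta^2/4,\qquad\ell_0=\lceil3/\theta^4\rceil .
\]
Then choose $\zeta$, $1/\Lambda$, $1/R$, $\beta$, $\mu$, $\eps$ in this order, each
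sufficiently small in terms of its predecessors. Here $R$ is an integer. Put
$\gamma=\mu^3/4$. Take $N_1$ from Lemma \ref{lem:maj}, large enough also for
Proposition \ref{P:bal} with $\delta$ in place of $\eps$. Finally choose $K_R$ large, and
$K_{R-1},\dots,K_0$ in this order, with $K_{i-1}$ sufficiently large in terms of $K_i$ and
$\G_{K_i}$. All these numbers stay fixed as $n\to\infty$.

For some translation of the cubes, nine tenths of the edges of $T^\circ$ are $\beta$-padded
and satisfy \eqref{eq:tight} for all the $K_i$. Keep only these edges. Apply
Lemma \ref{lem:cells} in every $K_0$-cube, and let $T^0$ be the union of the cells. For
$1\le i\le R$ we obtain $T^i$ from $T^{i-1}$ in two stages.

First, call $y\in T^{i-1}$ \emph{sparse} at a radius $\rho\in2^{\mathbb Z}$ if
$\sqrt{K_i}\le N(y,\rho)\le K_{i-1}$ and one of its lines $a,c$ has fewer than
$\kappa N(y,\rho)$ edges of $T^{i-1}$ in $\Ba(y,\rho)$. Go through these cases by decreasing
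$\rho$. If $y$ is still present, delete all edges of that line in $\Ba(y,\rho)$. No sparse
edge survives. Second, apply Lemma \ref{lem:cells} to what remains in every $K_i$-cube, and
let $T^i$ be the union of the cells. Each of them lies in one cell of $T^{i-1}$.

\begin{lemma}\label{lem:loss}
One has $|T^R|\ge|T^\circ|/2$.
\end{lemma}

\begin{proof}
By \eqref{eq:cubes}, the uses of Lemma \ref{lem:cells} cost $O_\beta(R\mu n^2)$ edges. Now
consider a deletion $(y,\rho)$ and a later deletion $(y',\rho')$ on the same line, in rounds
$i\le i'$ of the same parity. Then $|y-y'|>\rho$. Suppose that $\Ba(y,\rho/2)$ meets
$\Ba(y',\rho'/2)$. Then $\rho'>\rho$, so $i'\ge i+2$. Also
$\Ba(y,\rho)\subset\Ba(y',2\rho')$, so $\sqrt{K_i}\le LK_{i+1}$, which is false. Thus these
half-size balls are disjoint. Each contains $\gtrsim N(y,\rho)$ crossings of the line, and the
deletion costs at most $\kappa N(y,\rho)$ edges. So all first stages together cost
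$O(\kappa n^2)$ edges, independently of $R$.
\end{proof}

\subsection{The propagation lemma}

Fix $i$. Write $K=K_i$, $K'=K_{i-1}$ and $E=T^{i-1}\setminus T^i$. Call $z\in T^i$
\emph{good} if every ball $\Ba(z,\rho)$ contains at most $\delta N(z,\rho)^2$ edges of $E$, of
which at most $\delta N(z,\rho)$ lie on the line $a$ through $z$. By (Mx), only
$O(|E|/\delta)$ edges are not good.

Let $z$ be good, and let $Y\subset X$ be its cells in $T^i$ and $T^{i-1}$. Let $\rho_-$ and
$\rho_+$ be the largest powers of two not exceeding $\beta\rho_K(z)/2$ and
$\beta\rho_{K'}(z)$. Then $\Ba(z,2\rho_-)$ lies in the $K$-cube of $z$, and $\Ba(z,\rho_+)$ in
its $K'$-cube. There is $\sigma>0$, depending only on $\beta$ and $L$, with
$N(z,\rho_-)\ge\sigma K$ and $N(z,\rho_+)\ge\sigma K'$.

\begin{lemma}\label{lem:prop}
Let $\Omega\subset U(X)$ contain all but $\eps K$ vertices of $U(Y)$. Suppose that, for
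$\rho_-\le\rho\le\rho_+$, it cuts at most $2\delta N(z,\rho)^2$ edges of $T^i$ in
$\Ba(z,\rho)$. Then $|\Omega|\ge\theta\sigma K'$.
\end{lemma}

\begin{proof}
Let $\omega(\rho)$ count the vertices of $\Omega$ on edges of $T^i$ in $\Ba(z,\rho)$. We show
that $\omega(\rho)\ge\theta N(z,\rho)$ for all powers of two from $\rho_-$ to $\rho_+$.

The edge $z$ is good and not sparse. So its line $a$ has at least
$(\kappa-\delta)N(z,\rho_-)$ edges of $T^i$ in $\Ba(z,\rho_-)$. They belong to $Y$, and all but
$\eps K$ of their vertices $c$ lie in $\Omega$. This starts the induction.

Assume the claim for $\rho\le\rho_+/2$. A vertex counted by $\omega(\rho)$ lies on an edge
$y\in T^i$ with $N(z,\rho)/L\le N(y,\rho)\le K'$. As $y$ is not sparse, this vertex has at
least $\kappa N(z,\rho)/L$ edges of $T^{i-1}$ in $\Ba(z,2\rho)$. So at least
\[
\theta\kappa N(z,\rho)^2/(2L)\ge2\theta^2N(z,2\rho)^2
\]
edges of $T^{i-1}$ in this ball meet $\Omega$. Discard those in $E$ and those that are cut. At
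least $\theta^2N(z,2\rho)^2$ edges of $T^i$ remain, with both $a$ and $c$ in $\Omega$. Hence
$\omega(2\rho)\ge\theta N(z,2\rho)$.
\end{proof}

\begin{corollary}\label{cor:tied}
The cell $Y$ is tied to $X$, and $\dim V(X)\le\dim V(Y)\le\ell_0$.
\end{corollary}

\begin{proof}
Given a representation, a valuation and $u\in V(X)$, let $\Omega\subset U(X)$ be the set where
$|u/u_0|=\|u\|_Y$. The edges of $T^i$ in $\Ba(z,\rho_+)$ that it cuts belong to $X$. So
Proposition \ref{P:bal}, applied to $X\cap\Ba(z,\rho)$, gives the hypothesis of
Lemma \ref{lem:prop}. Thus $|\Omega|>\eps K'$, and $\|u\|_X=\|u\|_Y$.

For the dimension, run the first induction step of Lemma \ref{lem:prop} with $\Omega=U(Y)$.
With $N=N(z,2\rho_-)$, it gives $\theta^2N^2$ edges of $Y$ on at most $N$ vertices. They contain
a subsystem of minimum degree at least $\theta^2N$. By (Rk), its solutions form a space of
dimension at most $\ell_0$. It has more than $\eps K$ vertices in $U(Y)$, so $V(Y)$ restricts
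injectively to it by Lemma \ref{lem:maj}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:add}}

For $z\in T^i$, let $\ell_i(z)$ be the minimum of $\ell_0$ and the dimension of $V$ for the cell
of $z$. The numbers $\sum_{z\in T^i}(\Lambda-\ell_i(z))$ lie between $0$ and $\Lambda n^2$. So
for some $i$, which we may take independent of $n$,
\[
(\Lambda-\ell_0)|E|+\sum_{z\in T^i}\bigl(\ell_i(z)-\ell_{i-1}(z)\bigr)\le\Lambda n^2/R .
\]
It follows that $|E|=O(\ell_0n^2/\Lambda)$. On good edges the summand is
$\dim V(Y)-\dim V(X)\ge0$, by Corollary \ref{cor:tied}, and elsewhere it is at least $-\ell_0$.
Hence all but $\zeta n^2$ edges of $T^i$ are good and have $V(X)\to V(Y)$ bijective. Call these
edges \emph{regular}. By \eqref{eq:cubes}, $T^{i-1}$ has $O_{\beta,\gamma}(n^2/K'^2)$ cells.

\emph{Case 1: for infinitely many $n$, at least $\zeta n^2$ regular edges lie in cells $Y$ that
do not have a type in $\G_K$.} Some cell $X$ then contains $\eta K'^2$ such cells, with $\eta>0$
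independent of $K'$ and $n$. By \eqref{eq:tight}, none of them has a type in $\G_{K,n}$. Since
$K'$ is fixed, we may assume that $X$ and these cells are combinatorially independent of $n$.
Take the ultraproduct of the representations of $X$. It is admissible, the cells are tied to $X$,
and the restriction maps stay bijective. No cell is algebraic in it, since it would then have one
fixed type for infinitely many $n$. This contradicts Proposition \ref{P:trans}.

\emph{Case 2: the remaining case.} Let $E'$ consist of the edges of $T^i$ that are not regular, or
whose cell does not have a type in $\G_K$. Then $|E'|\le2\zeta n^2$. Call a cell \emph{standard} if
it has an edge outside $E'$. By (Mx) and Lemma \ref{lem:loss}, at least $|T^\circ|/4$ edges
$z\in T^i\setminus E'$ satisfy $|E'\cap\Ba(z,\rho)|\le\delta N(z,\rho)^2$ for all $\rho$. Call
them \emph{very good}. Fix a cell $X$ with $\gtrsim_{\beta,\gamma}K'^2$ very good edges.

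Choose coordinate vectors for all types in $\G_K$, over one number field $k$. Each standard cell
$Y\subset X$ then defines a $k$-structure on $\PP(V(X)^*)$, in which its vertices are rational. By
Lemma \ref{lem:maj}, any set of more than $\ell_0\eps K$ vertices of $U(Y)$ contains a projective
frame. So does any set of more than $\ell_0\eps K'$ vertices of $U(X)$. Two $k$-structures with a
common rational frame are equal.

Let $z\in X$ be very good. Let $\Omega$ be the set of vertices of $U(X)$ that are rational for the
structure of its cell. A standard cell in $X$ either has the same structure, and then no edge of it
is cut by $\Omega$, or has at most $\ell_0\eps K^2$ cut edges. For $\rho\ge\rho_-$, only
$O_{\beta,\gamma}(N(z,\rho)^2/K^2)$ cells meet $\Ba(z,\rho)$. Indeed, each cell has at least
$\gamma^2K^2$ edges, the $K$-cubes of side at most $\rho$ that meet this ball lie in
$\Ba(z,3\rho)$, and only $O(1)$ larger ones meet it. So $\Omega$ cuts at most
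$2\delta N(z,\rho)^2$ edges of $T^i$ in the ball, for $\rho_-\le\rho\le\rho_+$. By
Lemma \ref{lem:prop}, $|\Omega|\ge\theta\sigma K'$.

The sets $\Omega$ of two different structures share at most $\ell_0\eps K'$ vertices. So there are
$O(1/(\theta\sigma))$ such structures. Hence the standard cells with one common structure form a
subsystem $W\subset X$ with $\gtrsim_{\beta,\gamma}K'^2$ edges.

Choose a finite set $S$ of places of $k$, depending only on $\G_K$ and $N_1$. It is to contain the
archimedean places and those above primes at most $N_1$. We also require that $\mathcal O_S$ is
principal, and that all nonzero minors of the coordinate vectors of our types are $S$-units. Let
$v\notin S$, and let $Y$ be one of the cells of $W$. A linear form that is primitive at $v$ takes
unit values on the coordinate vectors of $Y$, except on a set that does not span. So $\|\cdot\|_Y$
at $v$ is proportional to the maximum norm in the coordinates of $Y$.

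All these cells are tied to $X$. After scaling, their coordinates define $\mathcal O_S$-lattices in
one $k$-form of $V(X)^*$, and we have just seen that these lattices are proportional at every
$v\notin S$. As $\mathcal O_S$ is principal, they are proportional. Represent each vertex of $W$ by a
primitive vector of one of them. Then all relations \eqref{eq:rel} on $W$ can be written with
$S$-unit coefficients. Since $K'$ is large in terms of $k$ and $S$, this contradicts
Proposition \ref{P:units}.

Both cases are impossible. This proves Theorem \ref{thm:add}, and with it Theorems \ref{thmC},
\ref{thmB} and \ref{thmA}. \qed

\end{document}
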